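\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\GSpin}{\mathrm{GSpin}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\sym}{\mathrm{Sym}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\bs}{\backslash}
\newcommand{\cT}{\mathcal T}

\begin{document}

\title{A converse theorem for $\GSpin$ groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the Satake parameters of the globally generic cuspidal representations of the quasi-split groups $\GSpin_{2n+1}$ and $\GSpin_{2n}$ over a number field by analytic properties of $L$-functions. In the even case the parameters are taken up to outer automorphism. The only twists required are by cusp forms on the single group $\GL_n$, and these may be confined to prescribed supercuspidal inertial classes at finitely many places. This restriction avoids all poles, so the criterion also covers endoscopic representations.
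\end{abstract}

\maketitle

\section{Introduction}

This article proves a converse theorem for the Rankin--Selberg $L$-functions of $\GSpin\times\GL$. Asgari, Cogdell and Shahidi \cite{acs} start from a globally generic cusp form $\pi$ on a general spin group and obtain analytic information about $L(s,\pi\times\tau)$. We ask how much information of this kind is needed to produce the cusp form from its Euler product.

The question comes from functoriality. The transfer from $\GSpin_{2n+1}$ and $\GSpin_{2n}$ to $\GL_{2n}$ \cite{as06,as14} rests on a converse theorem, and the reach of that method is limited by the number of twists the theorem consumes. For $\GL_N$, Cogdell and Piatetski-Shapiro require twists by $\GL_m$ for all $m\le N-1$ in \cite{cps94}, and for all $m\le N-2$ in \cite{cps99}. Jacquet conjectured that $m\le N/2$ is enough. The local form of the conjecture is a theorem of Jacquet and Liu \cite{jl} and of Chai \cite{chai}. For $N=2$, recent work weakens the hypotheses in other directions \cite{ak,blz}.

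Our main result is Theorem \ref{main}. It has three conditions. The first is the usual analytic requirement on $L(s,\pi\times\tau)$, imposed only for cuspidal $\tau$ on $\GL_n$ with prescribed supercuspidal components, up to unramified twist, at a finite set of places. The second is the Rankin--Selberg bound on the Satake parameters. The third is that the adjoint $L$-function has no pole at $s=1$. Together they are necessary and sufficient. For $\SO_{2n+1}$ one can also recover every local component (Corollary \ref{so}).

The work lies in Theorem \ref{gl}, which deduces automorphy on $\GL_{2n}$ from the first condition. The two series used there, and the spectral inversion that compares them, are those of \cite{cps94,cps99}. We carry the resulting identity through the root exchanges of Ginzburg, Rallis and Soudry \cite{grs} to the unipotent radical of the parabolic subgroup of type $(2,\dots,2)$. The stabilizer of the character there contains a copy of $\GL_2$, which supplies a new symmetry. A filtration in the style of Bernstein and Zelevinsky \cite{bz} then removes the unipotent integration. The return from $\GL_{2n}$ to the general spin groups is short, and uses the descent of Hundley and Sayag \cite{hs}.

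We do not obtain a new case of functoriality. For the exterior square of $\GL_5$, which would give the symmetric sixth power of $\GL_2$, our theorem needs twists by $\GL_5$, and the Langlands--Shahidi method provides them only up to $\GL_4$. The symmetric square of $\GL_3$ is also missed by one rank.

\tableofcontents

\section{The Preliminaries}

\subsection{Notation}
Let $k$ be a number field, $\A$ its ring of ad\`eles, and $\psi$ a nontrivial character of $k\bs\A$. At a finite place $w$, let $\varpi_w$ be a uniformizer and $q_w$ the size of the residue field. For a $k$-group $D$ write $[D]=D(k)\bs D(\A)$. We fix $n\ge1$ and put $H=\GL_{2n}$, acting on column vectors.

Let $T$ be a nonempty finite set of finite places. Put $k_T=\prod_{v\in T}k_v$, and let $\A^T$ be the ad\`eles away from $T$. Let $\rho=(\rho_v)_{v\in T}$ be a family of irreducible supercuspidal representations of the groups $\GL_n(k_v)$; for $n=1$ these are characters. We write $\cT(\rho)$ for the set of cuspidal automorphic representations $\tau$ of $\GL_n(\A)$ such that $\tau_v$ is an unramified twist of $\rho_v$ for every $v\in T$.

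By a \emph{candidate} we mean an irreducible admissible representation $\Pi=\otimes\Pi_w$ of $H(\A)$ with two properties: its central character is trivial on $k^\times$, and its Satake eigenvalues at $w$ are bounded by a fixed power of $q_w$. As in \cite{cps94}, the complete $L$-function $L(s,\Pi\times\tau)$ is \emph{nice} if it and $L(s,\tilde\Pi\times\tilde\tau)$ are entire and bounded in vertical strips, and
\[
L(s,\Pi\times\tau)=\varepsilon(s,\Pi\times\tau)L(1-s,\tilde\Pi\times\tilde\tau).
\]

\subsection{$\GSpin$ groups}\label{gspin}
Let $G$ be one of the following groups (see \cite[\S2]{acs}).
\begin{itemize}
\item \emph{Odd case:} the split group $\GSpin_{2n+1}$. We put $\mu=1$.
\item \emph{Even case:} the quasi-split group $\GSpin^\mu_{2n}$, $n\ge2$, attached to an id\`ele class character $\mu$ with $\mu^2=1$.
\end{itemize}
The connected center of $G$ is $\GL_1$, and ${}^LG$ has a standard representation of degree $2n$. Put
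\[
(r,r')=\begin{cases}(\wedge^2,\sym^2)&\text{in the odd case},\\ (\sym^2,\wedge^2)&\text{in the even case}.\end{cases}
\]

Fix a unitary id\`ele class character $\omega$. Let $S$ be a finite set of places containing the archimedean places and those where $\omega$ or $\mu$ ramifies. A \emph{Satake family} for $(G,\omega)$ is a family $t=(t_w)_{w\notin S}$ of semisimple classes in $\GL_{2n}(\C)$ such that:
\begin{itemize}
\item $t_w$ is the image of the Satake parameter of an unramified representation of $G(k_w)$ on which the connected center acts by $\omega_w$;
\item the eigenvalues of $t_w$ are bounded by a fixed power of $q_w$.
\end{itemize}
These classes satisfy
\begin{equation}\label{selfdual}
t_w\sim\omega_w(\varpi_w)\,t_w^{-1},\qquad \det t_w=(\mu\omega^n)_w(\varpi_w).
\end{equation}
In the odd case, $t_w$ and $\omega_w$ determine the Satake parameter in $\GSp_{2n}(\C)$. In the even case they determine it up to the outer automorphism.

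A \emph{completion} of $t$ is a candidate with Satake parameter $t_w$ at each $w\notin S$. For $\operatorname{Re}s\gg0$ define
\begin{align*}
L^S(s,t\times\bar t\,)&=\prod_{w\notin S}\det(1-t_w\otimes\bar t_w\,q_w^{-s})^{-1},\\
L^S(s,t,\Ad)&=\prod_{w\notin S}\det\bigl(1-\omega_w(\varpi_w)^{-1}r'(t_w)\,q_w^{-s}\bigr)^{-1}.
\end{align*}
The first is a Dirichlet series with nonnegative coefficients. The second is the $L$-function of the adjoint action on the derived Lie algebra of the dual group.

We quote the description of the generic spectrum. The implication from (i) to (ii) is due to Asgari and Shahidi \cite{as06,as14} and uses \cite{acs}. The other implication is due to Hundley and Sayag \cite{hs}.

\begin{thm}\label{descent}
For a Satake family $t$ the following are equivalent.
\begin{itemize}
\item[(i)] There is a globally generic cuspidal automorphic representation of $G(\A)$, on which the connected center acts by $\omega$, whose Satake parameter maps to $t_w$ for almost all $w$.
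\item[(ii)] For almost all $w$, the class $t_w$ is the Satake parameter of an isobaric sum $\Pi_1\boxplus\dots\boxplus\Pi_d$ of distinct unitary cuspidal representations such that each $L^S(s,\Pi_i,r\otimes\omega^{-1})$ has a pole at $s=1$.
\end{itemize}
\end{thm}

\subsection{Two series}\label{series}
Denote the standard basis of $k^{2n}$, in order, by
\[
b_1,\dots,b_n,a_1,\dots,a_n .
\]
For basis vectors $x,y$ and $g\in H$, let $g(x,y)$ be the coefficient of $x$ in $gy$. We use the following subgroups of $H$.
\begin{itemize}
\item $N$ is the group of upper triangular unipotent matrices, with its standard character $\psi$.
\item $P$ is the group of matrices with last row $(0,\dots,0,1)$.
\item $P'$ is the stabilizer of $b_1$.
\end{itemize}
Fix a permutation matrix $\alpha$ with $\alpha a_1=b_1$.

Let $\Pi$ be a candidate. Each $\Pi_w$ is the unique irreducible quotient of an induced representation $\Xi_w$ of Langlands type. We use smooth vectors at the archimedean places, and write $\Xi=\otimes\Xi_w=\Xi_T\otimes\Xi^T$. The Whittaker map $\xi\mapsto W_\xi$ is injective on $\Xi$. At a finite place $v$ it remains injective after restriction to $P(k_v)$, by Jacquet and Shalika \cite{js83}. Applying the outer automorphism of $H$ gives the same for $P'(k_v)$.

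For $\xi\in\Xi$ put
\[
U_\xi(g)=\sum_{p\in N(k)\bs P(k)}W_\xi(pg),\qquad
V_\xi(g)=\sum_{p\in N(k)\bs P'(k)}W_\xi(p\alpha g).
\]
These series converge absolutely and uniformly on compact sets, and define smooth functions of moderate growth. Moreover,
\begin{equation}\label{whit}
\int_{[N]}V_\xi(\alpha^{-1}ug)\psi^{-1}(u)\,du=W_\xi(g).
\end{equation}
See \cite[\S6]{cps94}; the statements for $V$ follow from those for $U$ by the outer automorphism. By construction $U_\xi$ is left invariant under $P(k)$, and $V_\xi$ is left invariant under the stabilizer of $a_1$ in $H(k)$.

\section{Unipotent Periods}

\subsection{The groups $R_c$}
For $c\in\{0,\frac12,1,\dots,n-1\}$ give the basis vectors the heights
\[
h_c(a_i)=i,\qquad h_c(b_i)=i-c.
\]
Let $R_c$ be the group of all $u\in H$ such that $ua_1=a_1$ and $u-1$ sends each basis vector into the span of those of strictly smaller height. No basis vector is higher than $a_n$, so $R_c\subset P$. Hence both $U_\xi$ and $V_\xi$ are left $R_c(k)$-invariant.

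Define a function on $H(\A)$ by
\begin{equation}\label{chi}
\chi(u)=\psi\Bigl(\sum_{i=1}^{n-1}\bigl(u(a_i,a_{i+1})+u(b_i,b_{i+1})\bigr)\Bigr).
\end{equation}
The entries in \eqref{chi} have height difference $1$. Therefore $\chi$ is a character of $[R_c]$ when $c$ is an integer.

The group $R_0$ is the unipotent radical of a parabolic subgroup of type $(2,\dots,2)$. To describe $R_{n-1}$, embed $\GL_n$ in $H$ as the group acting on the $b_i$ and fixing the $a_i$, and put $Z_n=\GL_n\cap N$. Let $Y\subset N$ be the unipotent radical of the standard parabolic subgroup of type $(n+1,1,\dots,1)$. Then
\[
R_{n-1}=Y\rtimes Z_n.
\]
On each factor $\chi$ is the standard character, and $\GL_n$ normalizes $(Y,\chi)$.

\subsection{Null subspaces}
Let $\xi\mapsto F_\xi$ be a linear map from $\Xi$ to continuous functions on $H(\A)$ with $F_\xi(g)=F_{g\xi}(1)$. Let $D$ be a unipotent $k$-subgroup such that $\chi$ is a character of $[D]$ and all $F_\xi$ are left $D(k)$-invariant. We write
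\[
F_\xi^{(D,\chi)}(g)=\int_{[D]}F_\xi(ug)\chi^{-1}(u)\,du .
\]
For $v\in T$ let $J_v(D)$ be the space of $(D(k_v),\chi)$-coinvariants of $\Xi_v$. For fixed $\xi^T\in\Xi^T$, the functional
\begin{equation}\label{functional}
\xi_T\longmapsto F^{(D,\chi)}_{\xi_T\otimes\xi^T}(1)
\end{equation}
factors through $J(D)=\bigotimes_{v\in T}J_v(D)$.

\begin{defi}
A \emph{null subspace} for $(F,D)$ is a subspace $M=\bigotimes_{v\in T}M_v$ of $J(D)$, with $0\ne M_v\subset J_v(D)$, on which \eqref{functional} vanishes for every $\xi^T\in\Xi^T$.
\end{defi}

A null subspace is nonzero by definition. We say that $\xi_T\otimes\xi^T$ \emph{lies over} $M$ if the image of $\xi_T$ in $J(D)$ belongs to $M$. We use the exactness of the coinvariant functors without further comment.

\section{Global Integrals}

From here through Section \ref{sec-aut}, $\Pi$ is a candidate such that $L(s,\Pi\times\tau)$ is nice for every $\tau\in\cT(\rho)$.

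Let $\tau$ be an irreducible subrepresentation of the space of automorphic forms on $\GL_n(\A)$, and let $\varphi\in\tau$. For $F=U$ or $V$ put
\[
I(s;F_\xi,\varphi)=\int_{[\GL_n]}F_\xi^{(Y,\chi)}(h)\,\varphi(h)\,|\det h|^{s-n/2}\,dh .
\]
We recall how Cogdell and Piatetski-Shapiro invert these integrals. See \cite{cps94,cps99}, and the account in \cite[Lecture 5]{cog} for a twisting group of arbitrary rank.

\begin{prop}\label{cps}
Let $\xi\in\Xi$.
\begin{itemize}
\item[(i)] The integral $I(s;U_\xi,\varphi)$ converges absolutely for $\operatorname{Re}s\gg0$, and $I(s;V_\xi,\varphi)$ converges absolutely for $\operatorname{Re}s\ll0$.
\item[(ii)] If $\tau$ is cuspidal and $L(s,\Pi\times\tau)$ is nice, the two integrals continue to the same entire function, which is bounded in vertical strips.
\item[(iii)] If, for this $\xi$, the conclusion of {\rm(ii)} holds for all $\tau$ and $\varphi$, then $U_\xi^{(Y,\chi)}(1)=V_\xi^{(Y,\chi)}(1)$.
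\end{itemize}
\end{prop}

In (ii), the integrals unfold to the products of the two sides of the local functional equations for $\GL_{2n}\times\GL_n$. Part (iii) is Mellin inversion in the determinant, followed by spectral theory on $\mathrm{SL}_n$.

\begin{prop}\label{start}
There is a null subspace for $(U-V,R_{n-1})$.
\end{prop}

\begin{proof}
For $v\in T$, the space $J_v(Y)$ is a smooth representation of $\GL_n(k_v)$. Let $M_v$ be its summand in the Bernstein component of $\tilde\rho_v$.

For $\operatorname{Re}s\gg0$, the local Rankin--Selberg integral \cite{jpss} is a nonzero invariant pairing between $J_v(Y)$ and $\rho_v|\det|^{s-n/2}$. Hence an unramified twist of $\tilde\rho_v$ is a quotient of $M_v$. Supercuspidal representations of $\GL_n(k_v)$ are generic, so the image $M_v'$ of $M_v$ in $J_v(R_{n-1})$ is nonzero.

Let $\xi$ lie over $M=\otimes M_v$, and let $\tau$ be as above. There are two cases.
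\begin{itemize}
\item Suppose $\tau_v$ is not an unramified twist of $\rho_v$ for some $v\in T$. Then there is no nonzero invariant pairing between $M_v$ and a twist of $\tau_v$ by a power of $|\det|$. Both integrals vanish in their domains of convergence.
\item Otherwise $\tau$ has a supercuspidal component. It is then cuspidal and belongs to $\cT(\rho)$, and Proposition \ref{cps}(ii) applies.
\end{itemize}
By Proposition \ref{cps}(iii), $M$ is a null subspace for $(U-V,Y)$.

For $z\in Z_n(\A)$ the vector $z\xi$ also lies over $M$. Integrating over $[Z_n]$ shows that $\otimes M'_v$ is a null subspace for $(U-V,R_{n-1})$.
\end{proof}

\section{Root Exchanges}

We adapt the exchange of \cite[\S7.1]{grs} so that it keeps track of a local subspace.

\begin{prop}\label{exchange}
Let $1\le c\le n-1$ be an integer. If $(U-V,R_c)$ has a null subspace, then so does $(U-V,R_{c-1})$.
\end{prop}

\begin{proof}
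Put $F=U-V$ and $B=R_{c-1/2}$, and measure heights by $h_{c-1/2}$. Let $C\subset B$ consist of the $u$ for which $u-1$ lowers heights by at least $1$. Write $E_{x,y}$ for the matrix unit sending $y$ to $x$. The entries of $B$ of height difference $\frac12$ make up the two vector groups
\[
X=\Bigl\{1+\sum_{i=c+1}^{n}x_iE_{b_i,a_{i-c+1}}\Bigr\},\qquad
X'=\Bigl\{1+\sum_{i=c+1}^{n}y_iE_{a_{i-c},b_i}\Bigr\}.
\]
The entry $(b_c,a_1)$ does not occur, because $B$ fixes $a_1$. We have
\[
R_c=CX,\qquad R_{c-1}=CX',\qquad B=CXX'.
\]

The group $C$ is normal in $B$ and $B/C$ is abelian. If $u\in[B,C]$, then $u-1$ lowers heights by at least $\frac32$. So $B$ preserves the character $\chi$ of $C$. Also $\chi$ is trivial on $X$ and on $X'$.

Let $x\in X$ and $y\in X'$. Modulo terms that lower heights by at least $\frac32$,
\[
[x,y]=xyx^{-1}y^{-1}\equiv1+(x-1)(y-1)-(y-1)(x-1).
\]
With the convention $x_c=0$, this gives
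\begin{equation}\label{pairing}
\chi([x,y])=\psi\Bigl(\sum_{i=c+1}^n y_i(x_{i-1}-x_i)\Bigr).
\end{equation}
The bilinear form in \eqref{pairing} is nondegenerate.

It follows that, for $v\in T$, the group $B(k_v)$ acts on $J_v(C)$ through a Heisenberg group with nontrivial central character, and that $X$ and $X'$ are complementary Lagrangians. By the Stone--von Neumann theorem \cite[Ch.~2, I]{mvw}, taking coinvariants under either Lagrangian is an equivalence from such representations to vector spaces. These coinvariants of $J_v(C)$ are $J_v(R_c)$ and $J_v(R_{c-1})$.

Let $M=\otimes M_v$ be a null subspace for $(F,R_c)$. By the preceding paragraph there is a $B(k_v)$-stable subspace $\widehat M_v\subset J_v(C)$ whose image in $J_v(R_c)$ is $M_v$, and its image $M'_v$ in $J_v(R_{c-1})$ is nonzero.

Let $\xi$ lie over $\otimes\widehat M_v$, and put $f=F_\xi^{(C,\chi)}$. This function is left $B(k)$-invariant and transforms by $\chi$ under $C(\A)$. For $y\in X'(k)$ the vector $y\xi$ lies over $M$. Therefore
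\[
0=\int_{[X]}f(xy)\,dx=\int_{[X]}f([x,y]\,yx)\,dx=\int_{[X]}\chi([x,y])f(x)\,dx .
\]
By \eqref{pairing}, these are all the Fourier coefficients of the continuous function $f$ on $[X]$. Hence $f(1)=0$.

Apply this to $y\xi$ for every $y\in X'(\A)$ and integrate over $[X']$. We find that $\otimes M'_v$ is a null subspace for $(F,R_{c-1})$.
\end{proof}

We can now eliminate $U$. For $\epsilon\in k$ define $s_\epsilon\in H(k)$ by
\[
s_\epsilon a_i=a_i+\epsilon b_i,\qquad s_\epsilon b_i=b_i\qquad(1\le i\le n),
\]
and put
\[
\Delta^\epsilon_\xi(g)=V_\xi(g)-V_\xi(s_\epsilon g).
\]
The function $\Delta^\epsilon_\xi$ is left invariant under every element of $H(k)$ that fixes both $a_1$ and $b_1$.

\begin{prop}\label{shalika}
For some $\epsilon\in k^\times$ there is a null subspace for $(\Delta^\epsilon,R_0)$.
\end{prop}

\begin{proof}
By Propositions \ref{start} and \ref{exchange}, $(U-V,R_0)$ has a null subspace. Choose a nonzero pure tensor $\eta$ in it.

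The element $s_\epsilon$ acts in the same way on each plane $\langle a_i,b_i\rangle$, so it normalizes $(R_0,\chi)$. The same holds with $\epsilon\in k_v$, and the resulting action on $J_v(R_0)$ is smooth. Thus $s_\epsilon\eta=\eta$ if $\epsilon\in k^\times$ is small enough at every place of $T$.

Since $s_\epsilon\in P(k)$, we have $U_\xi(s_\epsilon g)=U_\xi(g)$. With $F=U-V$ this gives $\Delta^\epsilon_\xi(g)=F_\xi(s_\epsilon g)-F_\xi(g)$. Consequently
\[
(\Delta^\epsilon_\xi)^{(R_0,\chi)}(1)=F_{s_\epsilon\xi}^{(R_0,\chi)}(1)-F_\xi^{(R_0,\chi)}(1).
\]
If $\xi$ lies over $\C\eta$, then so does $s_\epsilon\xi$, and both terms vanish.
\end{proof}

\section{Fourier Expansion}

Fix $\epsilon$ as in Proposition \ref{shalika} and write $\Delta=\Delta^\epsilon$. We remove the integration over $[R_0]$ two rows at a time.

For $1\le i\le n$ let $L_i$ be the span of the $a_j,b_j$ with $j\ge i$. Regard $\GL(L_i)$ as the subgroup of $H$ fixing the other basis vectors. Let $Q_i\subset\GL(L_i)$ be the subgroup fixing $a_i$ and $b_i$. Then $Q_n=1$, and for $i<n$
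\[
Q_i=A_i\rtimes\GL(L_{i+1}),\qquad A_i=1+\Hom(L_{i+1},\langle a_i,b_i\rangle).
\]
The characters of $[A_i]$ are
\[
\chi_\theta(u)=\psi\bigl(\operatorname{tr}(\theta\circ(u-1))\bigr),\qquad \theta\in\Hom_k(\langle a_i,b_i\rangle,L_{i+1}).
\]
The same formula describes the characters of $A_i(k_v)$. Over any field, the injective maps $\theta$ form a single orbit under $\GL(L_{i+1})$, and over $k_v$ this orbit is open. The restriction of $\chi$ to $A_i$ corresponds to the map $a_i\mapsto a_{i+1}$, $b_i\mapsto b_{i+1}$, whose stabilizer is $Q_{i+1}$.

Put $D_i=A_1\cdots A_{i-1}$. Thus $D_1=1$ and $D_n=R_0$, and $Q_i$ normalizes $(D_i,\chi)$.

\begin{lem}\label{bzlem}
Let $v\in T$ and $i<n$. Let $M'_v\subset J_v(D_{i+1})$ be stable under $Q_{i+1}(k_v)$. Then there is a $Q_i(k_v)$-stable subspace $M_v\subset J_v(D_i)$ such that:
\begin{itemize}
\item[(i)] the image of $M_v$ in $J_v(D_{i+1})$ is $M'_v$;
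\item[(ii)] the $(A_i(k_v),\chi_\theta)$-coinvariants of $M_v$ vanish whenever $\theta$ is not injective.
\end{itemize}
\end{lem}

\begin{proof}
We use the construction of \cite[\S\S2, 5]{bz}. By Fourier transform, the smooth $A_i(k_v)$-module $J_v(D_i)$ is the space of compactly supported sections of a sheaf on the dual group of $A_i(k_v)$. The sheaf is equivariant under $\GL(L_{i+1})(k_v)$, and its stalk at a character is the corresponding space of coinvariants. In particular, its stalk at $\chi$ is $J_v(D_{i+1})$.

The sections supported in the open orbit form the subrepresentation compactly induced from this stalk, from $(A_iQ_{i+1})(k_v)$ to $Q_i(k_v)$. Let $M_v$ consist of the functions in that induced representation with values in $M'_v$. Its stalk at $\chi$ is $M'_v$, and its stalks outside the open orbit are zero.
\end{proof}

\begin{prop}\label{identity}
There is a nonzero pure tensor $\xi_T\in\Xi_T$ such that $\Delta_{\xi_T\otimes\xi^T}(1)=0$ for all $\xi^T\in\Xi^T$.
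\end{prop}

\begin{proof}
We show by descending induction on $i$ that $(\Delta,D_i)$ has a $Q_i(k_T)$-stable null subspace. The case $i=n$ is Proposition \ref{shalika}, and the case $i=1$ is the assertion.

Let $M'=\otimes M'_v$ be such a subspace for $i+1$, and let $M=\otimes M_v$ be given by Lemma \ref{bzlem}. Let $\xi$ lie over $M$. Consider the Fourier coefficient at $\chi_\theta$ of the continuous function
\[
u\longmapsto\Delta_\xi^{(D_i,\chi)}(u),\qquad u\in[A_i].
\]
If $\theta$ is not injective, the coefficient vanishes by Lemma \ref{bzlem}(ii), applied at any one place of $T$.

If $\theta$ is injective, there is $\gamma\in\GL(L_{i+1})(k)$ with $\chi_\theta(u)=\chi(\gamma u\gamma^{-1})$. Since $\gamma\in Q_1(k)$, the function $\Delta_\xi$ is left $\gamma$-invariant. After a change of variables the coefficient becomes
\[
\Delta_{\gamma\xi}^{(D_{i+1},\chi)}(1).
\]
The space $M$ is stable under $\gamma$, so $\gamma\xi$ lies over $M'$ and the coefficient vanishes.

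All Fourier coefficients are zero, and therefore $\Delta_\xi^{(D_i,\chi)}(1)=0$.
\end{proof}

\section{Automorphy on $\GL_{2n}$}\label{sec-aut}

\begin{thm}\label{gl}
Let $\Pi$ be a candidate. Suppose that $L(s,\Pi\times\tau)$ is nice for every $\tau\in\cT(\rho)$. Then there is an irreducible automorphic representation $\Pi'$ of $\GL_{2n}(\A)$ with $\Pi'_w\cong\Pi_w$ for all $w\notin T$.
\end{thm}

\begin{proof}
Fix $\xi_T$ as in Proposition \ref{identity}, and a compact open subgroup $K\subset H(k_T)$ that fixes it. Let $\xi=\xi_T\otimes\xi^T$ with $\xi^T$ arbitrary.

\smallskip\noindent{\bf Step 1.}
For a nonzero vector $x\in k^{2n}$, choose $\gamma\in H(k)$ with $\gamma a_1=x$ and put $V^x(g)=V_\xi(\gamma^{-1}g)$. This does not depend on $\gamma$. It satisfies $V^{\delta x}(\delta g)=V^x(g)$ for all $\delta\in H(k)$.

Put $x_0=s_\epsilon^{-1}a_1=a_1-\epsilon b_1$. Proposition \ref{identity} says that $V^{a_1}=V^{x_0}$ on $KH(\A^T)$. That set is stable under left translation by any $\gamma\in H(k)$ whose image in $H(k_T)$ lies in $K$. For such $\gamma$ we get
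\begin{equation}\label{move}
V^{\gamma a_1}=V^{\gamma x_0}\quad\text{on }KH(\A^T).
\end{equation}

Since $\epsilon\neq0$, there is a linear form $\lambda$ on $k^{2n}$ with $\lambda(a_1)=1$ and $\lambda(x_0)=0$. For $x\in k^{2n}$ define
\[
\gamma_x(y)=y+\lambda(y)(x-a_1).
\]
Then $\gamma_xa_1=x$ and $\gamma_xx_0=x_0$. If $x$ is close enough to $a_1$ in $k_T^{2n}$, then $\gamma_x\in K$, and \eqref{move} gives
\[
V^x=V^{x_0}=V^{a_1}\quad\text{on }KH(\A^T).
\]
Choose an open subgroup $K'\subset K$ so small that this applies to every rational $x\in K'a_1$. Put $H'=K'H(\A^T)$. Then the restriction of $V_\xi=V^{a_1}$ to $H'$ is left invariant under $H(k)\cap H'$. The group $K'$ does not depend on $\xi^T$.

\smallskip\noindent{\bf Step 2.}
Weak approximation gives $H(\A)=H(k)H'$. So $V_\xi|_{H'}$ extends uniquely to a function $\varphi_{\xi^T}$ on $[H]$. It is smooth, right $K'$-invariant, and transforms by the central character of $\Pi$.

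For a compact open subgroup $K_f$ of the finite ad\`elic group, the set $H(k)\bs H(\A)/H(k_\infty)K_f$ is finite and has representatives in $H'$. Hence $\varphi_{\xi^T}$ inherits moderate growth from $V_\xi$. The map $\xi^T\mapsto\varphi_{\xi^T}$ is $H(\A^T)$-equivariant, and $\Xi_\infty$ has an infinitesimal character. So $\varphi_{\xi^T}$ is an automorphic form whenever $\xi^T$ is finite under a maximal compact subgroup.

\smallskip\noindent{\bf Step 3.}
We check that $\varphi_{\xi^T}\ne0$ when $\xi^T\neq0$. Suppose that $V_\xi$ vanishes on $H'$. It is left invariant under $\alpha^{-1}P'(k)\alpha$, and $P'(k)$ is dense in $P'(k_T)$. Therefore $V_\xi(\alpha^{-1}g)=0$ for all $g\in P'(k_T)\alpha H(\A^T)$.

This set is stable under left translation by $N(\A)$, so \eqref{whit} shows that $W_\xi$ vanishes on it. As $W_{\xi^T}\neq0$, the Whittaker function of $\alpha\xi_v$ vanishes on $P'(k_v)$ for some $v\in T$. This contradicts the theorem of Jacquet and Shalika recalled in \S\ref{series}.

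\smallskip\noindent{\bf Step 4.}
Pass to vectors that are finite under a maximal compact subgroup, and choose $\xi^T$ generating $\Xi^T$. The module generated by the nonzero automorphic form $\varphi_{\xi^T}$ has an irreducible quotient $\Pi'$, in which the image of $\varphi_{\xi^T}$ is nonzero. We obtain a nonzero map $\Xi^T\to\Pi'$ that is equivariant away from $T$. For $w\notin T$ it follows that $\Pi'_w$ is an irreducible quotient of $\Xi_w$, and hence $\Pi'_w\cong\Pi_w$.
\end{proof}

\section{Global $L$-functions}

We return to the groups $G$ of \S\ref{gspin}.

\begin{thm}\label{main}
Let $t$ be a Satake family for $(G,\omega)$. The following are equivalent.
\begin{itemize}
\item[(i)] There is a globally generic cuspidal automorphic representation of $G(\A)$, on which the connected center acts by $\omega$, whose Satake parameter maps to $t_w$ for almost all $w$.
\item[(ii)] After enlarging $S$, the following three conditions hold.
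\begin{itemize}
\item[(a)] For some completion $\Pi$ of $t$, and some $T$ and $\rho$, the function $L(s,\Pi\times\tau)$ is nice for every $\tau\in\cT(\rho)$.
\item[(b)] The Dirichlet series $L^S(s,t\times\bar t\,)$ converges for $s>1$.
\item[(c)] The function $L^S(s,t,\Ad)$ has no pole at $s=1$.
\end{itemize}
\end{itemize}
The meromorphic continuation needed to state {\rm(c)} is a consequence of {\rm(a)}. When {\rm(ii)} holds, the transfer to $\GL_{2n}$ of the representation in {\rm(i)} agrees with $\Pi$ at every place outside $T$.
\end{thm}

In (ii) it is understood that $S$ contains $T$.

\begin{proof}
Assume (ii), and let $\Pi'$ be given by Theorem \ref{gl}. By Langlands \cite{lan}, $\Pi'$ is a constituent of the representation induced from
\[
\Pi_1|\det|^{e_1}\otimes\dots\otimes\Pi_d|\det|^{e_d},
\]
where $\Pi_i$ is unitary cuspidal on $\GL_{n_i}(\A)$ and $e_i$ is real. The $\Pi_i$ are unramified outside $S$. By \eqref{selfdual} the central character of $\Pi'$ is unitary, so $\sum n_ie_i=0$. We have
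\begin{equation}\label{rs}
L^S(s,t\times\bar t\,)=\prod_{i,j}L^S(s+e_i+e_j,\Pi_i\times\tilde\Pi_j)
\end{equation}
and
\begin{equation}\label{ad}
\begin{split}
L^S(s,t,\Ad)={}&\prod_iL^S(s+2e_i,\Pi_i,r'\otimes\omega^{-1})\\
&\times\prod_{i<j}L^S(s+e_i+e_j,\Pi_i\times\Pi_j\omega^{-1}).
\end{split}
\end{equation}
In particular both functions are meromorphic.

We use the following facts about unitary cuspidal representations $\sigma$ and $\sigma'$ of general linear groups \cite{js81,sh81,sh97}.
\begin{itemize}
\item $L^S(s,\sigma\times\sigma')$ converges absolutely for $\operatorname{Re}s>1$ and has no zero in $\operatorname{Re}s\ge1$.
\item It has a pole at $s=1$ exactly when $\sigma'\cong\tilde\sigma$, and that pole is simple.
\item The partial symmetric and exterior square $L$-functions of $\sigma$, twisted by a unitary character, have no zero at $s=1$.
\end{itemize}

Let $e=\min e_i$. At $s=1-2e$, every factor of \eqref{rs} is evaluated at a real point $\ge1$, so none vanishes. A diagonal factor with $e_i=e$ has a pole there. By (b) we must have $e\ge0$. Since $\sum n_ie_i=0$, all the $e_i$ are zero.

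No factor of \eqref{ad} now vanishes at $s=1$. By (c), none has a pole there. By \eqref{selfdual} and the uniqueness of isobaric decompositions \cite{js81}, for each $i$ there is a $j$ with $\tilde\Pi_i\otimes\omega\cong\Pi_j$. If this held with $j\neq i$, the second product in \eqref{ad} would contain a factor with a pole. Hence $\Pi_i\cong\tilde\Pi_i\otimes\omega$ for every $i$, and the $\Pi_i$ are distinct.

The left side of
\begin{equation}\label{factor}
L^S(s,\Pi_i\times\Pi_i\omega^{-1})=L^S(s,\Pi_i,r\otimes\omega^{-1})\,L^S(s,\Pi_i,r'\otimes\omega^{-1})
\end{equation}
therefore has a pole at $s=1$. The last factor has none, so $L^S(s,\Pi_i,r\otimes\omega^{-1})$ has one. Theorem \ref{descent} gives (i).

Unitary parabolic induction on general linear groups preserves irreducibility. Thus $\Pi'=\Pi_1\boxplus\dots\boxplus\Pi_d$, which proves the last assertion of the theorem.

Conversely, assume (i). Let $\Pi=\Pi_1\boxplus\dots\boxplus\Pi_d$ be given by Theorem \ref{descent}, and enlarge $S$ so that $\Pi$ is a completion of $t$. Choose a finite place $v$ where $\Pi$ is unramified and add it to $S$. Put $T=\{v\}$, and let $\rho_v$ be any supercuspidal representation, ramified if $n=1$.

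No $\tau\in\cT(\rho)$ is a twist of any $\tilde\Pi_i$ by a power of $|\det|$, because $\tau_v$ is ramified. So each $L(s,\Pi_i\times\tau)$ is nice (see \cite{cog}), which gives (a). Condition (b) follows from \eqref{rs}. The pole of the left side of \eqref{factor} is simple, so the last factor there has no pole at $s=1$. Since the $\Pi_i$ are distinct and $\Pi_i\cong\tilde\Pi_i\otimes\omega$, formula \eqref{ad} gives (c).
\end{proof}

Let $\pi=\otimes\pi_w$ be an irreducible admissible representation of $\GSpin_{2n+1}(\A)$ with generic local components, unitary automorphic central character and polynomially bounded Satake parameters. The local transfers of the $\pi_w$ (see \cite{hk} for the finite places) give a natural completion $\Pi$, for which $L(s,\Pi\times\tau)=L(s,\pi\times\tau)$. Conditions (a)--(c) for this completion then imply that $\pi$ is nearly equivalent to a globally generic cuspidal representation. When the central character is trivial we can identify $\pi$ itself.

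\begin{cor}\label{so}
Let $\pi$ be an irreducible admissible representation of the split group $\SO_{2n+1}(\A)$ with generic local components. Suppose that its Satake parameters form a Satake family. Suppose also that there are pairs $(T,\rho)$ and $(T',\rho')$, with $T\cap T'=\emptyset$, such that:
\begin{itemize}
\item $L(s,\pi\times\tau)$ is nice for all $\tau\in\cT(\rho)\cup\cT(\rho')$;
\item conditions {\rm(b)} and {\rm(c)} hold for some $S\supset T\cup T'$.
\end{itemize}
Then $\pi$ is isomorphic to a globally generic cuspidal automorphic representation.
\end{cor}

\begin{proof}
We use the results of Jiang and Soudry \cite{js03,js04}, together with the Langlands classification at the archimedean places. The local transfer to $\GL_{2n}$ is injective on generic representations and preserves the twisted local factors. Moreover, the global transfer of a globally generic cuspidal representation is the local transfer at every place.

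Let $\Pi$ be the restricted tensor product of the local transfers of the $\pi_w$. Theorem \ref{main}, with $\omega=1$, gives a globally generic cuspidal representation $\pi'$ of $\SO_{2n+1}(\A)$ whose transfer agrees with $\Pi$ outside $T$. That transfer is determined by its Satake parameters, so the same theorem for $T'$ shows that it also agrees with $\Pi$ outside $T'$. It is therefore equal to $\Pi$, and $\pi'_w\cong\pi_w$ for all $w$.
\end{proof}

\begin{rem}
Condition (c) is needed even when all twists of rank at most $n$ are nice. Take two distinct cuspidal representations $\sigma_1,\sigma_2$ of $\mathrm{PGL}_2$ over $\mathbb Q$ that are spherical at every place. By Ramakrishnan \cite{ram}, $\sigma_1\boxtimes\sigma_2$ is cuspidal on $\GL_4$, so its twists by $\GL_1$ and $\GL_2$ are nice. Each local parameter has the form $\nu_1\oplus\nu_2\oplus\nu_2^{-1}\oplus\nu_1^{-1}$ and hence factors through $\mathrm{Sp}_4(\C)$. However, the symmetric square $L$-function is
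\[
\zeta^S(s)\,L^S(s,\sym^2\sigma_1\times\sym^2\sigma_2),
\]
which has a pole at $s=1$. This Satake family for $\GSpin_5$ comes from no globally generic cusp form.
\end{rem}

\begin{thebibliography}{99}

\bibitem{ak} S. Agarwal and M. Krishnamurthy, \emph{A converse theorem for $\GL(2)$ over global fields without root numbers}, arXiv:2611.02217.

\bibitem{acs} M. Asgari, J. W. Cogdell and F. Shahidi, \emph{Rankin--Selberg $L$-functions for $\GSpin\times\GL$ groups}, arXiv:2409.17323.

\bibitem{as06} M. Asgari and F. Shahidi, \emph{Generic transfer for general spin groups}, Duke Math. J. 132 (2006), 137--190.

\bibitem{as14} M. Asgari and F. Shahidi, \emph{Image of functoriality for general spin groups}, Manuscripta Math. 144 (2014), 609--638.

\bibitem{bz} I. N. Bernstein and A. V. Zelevinsky, \emph{Representations of the group $\GL(n,F)$ where $F$ is a non-archimedean local field}, Russian Math. Surveys 31 (1976), 1--68.

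\bibitem{blz} A. R. Booker, M. Lee and N. Zubrilina, \emph{Towards a twistless converse theorem}, arXiv:2611.07921.

\bibitem{chai} J. Chai, \emph{Bessel functions and local converse conjecture of Jacquet}, J. Eur. Math. Soc. 21 (2019), 1703--1728.

\bibitem{cog} J. W. Cogdell, \emph{$L$-functions and converse theorems for $\GL_n$}, in Automorphic Forms and Applications, IAS/Park City Math. Ser. 12, Amer. Math. Soc., 2007.

\bibitem{cps94} J. W. Cogdell and I. I. Piatetski-Shapiro, \emph{Converse theorems for $\GL_n$}, Publ. Math. IH\'ES 79 (1994), 157--214.

\bibitem{cps99} J. W. Cogdell and I. I. Piatetski-Shapiro, \emph{Converse theorems for $\GL_n$, II}, J. Reine Angew. Math. 507 (1999), 165--188.

\bibitem{grs} D. Ginzburg, S. Rallis and D. Soudry, \emph{The Descent Map from Automorphic Representations of $\GL(n)$ to Classical Groups}, World Scientific, 2011.

\bibitem{hk} V. Heiermann and Y. Kim, \emph{On the generic local Langlands correspondence for $\GSpin$ groups}, arXiv:1312.6482.

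\bibitem{hs} J. Hundley and E. Sayag, \emph{Descent construction for $\GSpin$ groups}, Mem. Amer. Math. Soc. 243 (2016), no. 1148.

\bibitem{jl} H. Jacquet and B. Liu, \emph{On the local converse theorem for $p$-adic $\GL_n$}, Amer. J. Math. 140 (2018), 1399--1422.

\bibitem{jpss} H. Jacquet, I. I. Piatetski-Shapiro and J. Shalika, \emph{Rankin--Selberg convolutions}, Amer. J. Math. 105 (1983), 367--464.

\bibitem{js81} H. Jacquet and J. Shalika, \emph{On Euler products and the classification of automorphic representations, I and II}, Amer. J. Math. 103 (1981), 499--558 and 777--815.

\bibitem{js83} H. Jacquet and J. Shalika, \emph{The Whittaker models of induced representations}, Pacific J. Math. 109 (1983), 107--120.

\bibitem{js03} D. Jiang and D. Soudry, \emph{The local converse theorem for $\SO(2n+1)$ and applications}, Ann. of Math. 157 (2003), 743--806.

\bibitem{js04} D. Jiang and D. Soudry, \emph{Generic representations and local Langlands reciprocity law for $p$-adic $\SO_{2n+1}$}, in Contributions to Automorphic Forms, Geometry, and Number Theory, Johns Hopkins Univ. Press, 2004, 457--519.

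\bibitem{lan} R. P. Langlands, \emph{On the notion of an automorphic representation}, Proc. Sympos. Pure Math. 33, Part 1 (1979), 203--207.

\bibitem{mvw} C. M{\oe}glin, M.-F. Vign\'eras and J.-L. Waldspurger, \emph{Correspondances de Howe sur un corps $p$-adique}, Lecture Notes in Math. 1291, Springer, 1987.

\bibitem{ram} D. Ramakrishnan, \emph{Modularity of the Rankin--Selberg $L$-series, and multiplicity one for $\mathrm{SL}(2)$}, Ann. of Math. 152 (2000), 45--111.

\bibitem{sh81} F. Shahidi, \emph{On certain $L$-functions}, Amer. J. Math. 103 (1981), 297--355.

\bibitem{sh97} F. Shahidi, \emph{On non-vanishing of twisted symmetric and exterior square $L$-functions for $\GL(n)$}, Pacific J. Math. 181 (1997), 311--322.

\end{thebibliography}

\end{document}
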